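\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}
\usepackage{enumitem}
\setlist{itemsep=0pt, topsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ceiling}[1]{\left\lceil#1\right\rceil}
\renewcommand{\Pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tbf}[1]{\textbf{#1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\TP}{\mathcal{TP}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\tc}{\mathrm{tc}}
\newcommand{\base}{\mathrm{base}}
\newcommand{\fan}{\mathrm{fan}}

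\title{Partitioning graphs into monochromatic components:\\ the order of magnitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A conjecture of Erd\H{o}s, Gy\'arf\'as, and Pyber (1991) asks for a partition of every $r$-colored complete graph into $r-1$ monochromatic trees, and a conjecture of Fujita, Furuya, Gy\'arf\'as, and T\'oth (2012) asks for $(r-1)\alpha$ trees in graphs of independence number $\alpha$. Haxell and Kohayakawa (1996) found $r$ trees in all sufficiently large complete graphs, and the recent counterexamples to Ryser's conjecture show that $r$ can be necessary.

We show that both conjectures are wrong by an unbounded factor, and we determine that factor: the correct number of trees is $\Theta(\alpha r\log r)$ for all $r\geq 2$ and $\alpha\geq 1$. For the complete graph $K_n$ with $n\geq r\log^2 r$, the correct number is $\Theta\big(r\log(n/r)/\log(2+n/r^2)\big)$. Finally, we show that a partition of $K_n$ into at most $r$ trees of distinct colors exists once $n\geq r^{O(1)}2^r$. The previous bound was larger than $r!$, and the new one is best possible up to the polynomial factor.
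\end{abstract}

\section{Introduction}

Let $\tp_r(G)$, the \tbf{tree partition number} of a graph $G$, be the least $s$ such that, however the edges of $G$ are colored with $r$ colors, $V(G)$ is the disjoint union of the vertex sets of at most $s$ monochromatic trees. If the trees may overlap, we get the \tbf{tree cover number} $\tc_r(G)$. A single vertex counts as a tree of any color.

The monochromatic stars centered at the vertices of a maximal independent set cover $G$, so
\begin{equation}\label{eq:trivial}
\tc_r(G)\leq r\alpha(G).
\end{equation}
Ryser's conjecture is equivalent to the statement that $r$ can be replaced by $r-1$ on the right side of \eqref{eq:trivial} (see \cite{DKMS}). The next two conjectures say that the same bound holds for partitions.

\begin{conjecture}[Erd\H{o}s, Gy\'arf\'as, Pyber 1991 \cite{EGP}]\label{con:EGP}
If $r\geq 2$, then $\tp_r(K_n)\leq r-1$ for every $n$.
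\end{conjecture}

\begin{conjecture}[Fujita, Furuya, Gy\'arf\'as, T\'oth 2012 \cite{FFGT}]\label{con:FFGT}
If $r\geq 2$, then $\tp_r(G)\leq (r-1)\alpha(G)$ for every graph $G$.
\end{conjecture}

Their authors proved Conjecture \ref{con:EGP} for $r\leq 3$ and Conjecture \ref{con:FFGT} for $r=2$. The main evidence for general $r$ is a theorem of Haxell and Kohayakawa \cite{HK}, which we state with the improved bound on $n$ due to Bal and DeBiasio \cite{BD}.

\begin{theorem}[Haxell, Kohayakawa 1996; Bal, DeBiasio 2017]\label{thm:HK}
If $r\geq 2$ and $n\geq 3r^2r!\log r$, then every $r$-colored $K_n$ has a partition into at most $r$ monochromatic trees of distinct colors.
\end{theorem}

Two recent preprints of OpenAI \cite{OAI} disprove Ryser's conjecture by showing that $\tc_r(K_n)=r$ occurs for infinitely many $r$. Thus $r-1$ must be raised to at least $r$ in both conjectures. By \eqref{eq:trivial}, no argument about covers can raise it further. This leaves the question which is specific to partitions: how much does it cost to make the trees disjoint?

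As far as we know, the best published bounds valid for graphs of every order come from cycle partitions. They are $\tp_r(K_n)=O(r^2\log r)$ \cite{EGP} and S\'ark\"ozy's bound $\tp_r(G)\leq 25(\alpha r)^2\log(\alpha r)$, where $\alpha=\alpha(G)$ \cite{Sar}. The bound of $100r\log r$ cycles in \cite{GRSS} requires $n$ to be large. In the other direction, Li and Wang \cite{LW} recently found colorings of complete graphs which need $(1-o(1))r\log\log r$ monochromatic \emph{paths}. Their proof uses the nearly perfect matching inside a path, and so it does not apply to trees.

\subsection{Arbitrary graphs}

Our main result is that disjointness costs a factor of order $\log r$, whatever the independence number.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that for all $r\geq 2$ and $\alpha\geq 1$,
\begin{enumerate}[label=(\roman*)]
\item every graph $G$ with $\alpha(G)=\alpha$ satisfies $\tp_r(G)\leq \alpha r(\log r+5)$, and
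\item some graph $G$ with $\alpha(G)=\alpha$ satisfies $\tp_r(G)\geq c\,\alpha r\log r$.
\end{enumerate}
\end{theorem}

In particular $\max_n\tp_r(K_n)=\Theta(r\log r)$, so Conjecture \ref{con:EGP} remains false when $r-1$ is replaced by any linear function of $r$.

\subsection{Complete graphs}

By Theorem \ref{thm:HK}, the function $\tp_r(K_n)$ must eventually fall from order $r\log r$ back to order $r$ as $n$ grows. We describe the rise and the fall.

\begin{theorem}\label{thm:complete}
For all $r\geq 3$ and $n\geq r\log^2 r$,
\[\tp_r(K_n)=\Theta\left(\frac{r\log(n/r)}{\log(2+n/r^2)}\right),\]
where the implied constants are absolute.
\end{theorem}

So for fixed $\epsilon>0$, the tree partition number has order $r\log r$ when $r^{1+\epsilon}\leq n\leq r^2$, and it has order $r$ when $n\geq r^{2+\epsilon}$.

\subsection{Trees of distinct colors}

Theorem \ref{thm:complete} shows that some condition on $n$ is needed in Theorem \ref{thm:HK}. Following \cite{BD}, say that $G$ has property $\TP_r$ if every $r$-coloring of $G$ admits a partition into at most $r$ monochromatic trees of distinct colors. Let $n_0(r)$ be the least positive integer such that $K_n$ has property $\TP_r$ for all $n\geq n_0(r)$. DeBiasio, Kamel, McCourt, and Sheats \cite[Section 6]{DKMS} explain why the method behind Theorem \ref{thm:HK} cannot give an essentially better bound on $n_0(r)$. With a different method we determine $n_0(r)$ up to a polynomial factor.

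\begin{theorem}\label{thm:distinct}
There are absolute constants $c,C>0$ such that $c\,2^r\leq n_0(r)\leq r^C2^r$ for all $r\geq 2$. In particular, $\tp_r(K_n)\leq r$ whenever $n\geq r^C2^r$.
\end{theorem}

The trees in \cite{HK,BD} have radius at most 2, while ours may have larger radius.

\section{Overview and notation}

\subsection{Overview}

The $r$ stars at a vertex $v$ cover its neighborhood, and they fail to be disjoint only because they all use $v$. Everything therefore depends on whether other vertices can do the work of $v$.

In Section \ref{sec:examples} we build a coloring in which they cannot. The vertices are grouped into small sets, and a monochromatic component can only be held together by the vertices of one such set. Each set is responsible for many more components than it has vertices, so a partition uses only a small fraction of these components. Under this restriction the components cover the graph about as slowly as random sets of density $O(1/r)$ would.

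Section \ref{sec:lemmas} contains the tools for the upper bounds. The main one is Lemma \ref{lem:sample}. It implies that if every vertex is given to a random color, then for an average $v$, all but $O(r^2)$ neighbors of $v$ are covered by $O(r)$ disjoint trees. This holds in every graph, with no dependence on its order or its degrees.

In Section \ref{sec:alpha} we deduce Theorem \ref{thm:main} by removing one neighborhood at a time. In Section \ref{sec:complete} we prove the upper bounds in Theorems \ref{thm:complete} and \ref{thm:distinct}. For the latter, we use a set-pair inequality to choose $v$ so that each vertex missed by Lemma \ref{lem:sample} can be attached along a short path.

\subsection{Notation}

In an $r$-colored graph $G$, the spanning subgraph formed by the edges of color $i$ is $G_i$. We write $N_i(v)$ and $\deg_i(v)$ for the neighborhood and degree of $v$ in $G_i$, and $N[v]$ for $N(v)\cup\{v\}$. A logarithm without a base is natural, and all implied constants are absolute.

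We use two standard facts without further comment. If $X$ is a sum of independent indicator variables with $\E X\geq \mu$, then $\Pr{X\leq \mu/2}\leq e^{-\mu/8}$ (Chernoff). A digraph on $N$ vertices with all out-degrees at most $d$ has an independent set of size at least $N/(2d+1)$ (Tur\'an).

\section{Examples and observations}\label{sec:examples}

\subsection{Lower bounds on the tree partition number}

\begin{observation}\label{obs:half}
If $n\geq r\geq 2$, then $\tp_r(K_n)\geq r/2$.
\end{observation}

\begin{proof}
Split the vertices into nonempty sets $V_1,\dots,V_r$, and give the color $i+j \pmod r$ to the edges between $V_i$ and $V_j$ (allowing $i=j$). A monochromatic tree meets at most two of the sets.
\end{proof}

The main construction uses the following property of squares, which underlies the tournaments of Graham and Spencer \cite{GS}.

\begin{lemma}\label{lem:squares}
Let $\ell$ be an odd prime power and let $Q$ be the set of squares in $\F_\ell$, including $0$. Any $t$ translates of $Q$ leave at least $2^{-t}\ell-t\sqrt{\ell}$ elements of $\F_\ell$ uncovered.
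\end{lemma}

\begin{proof}
We may assume that $1\leq t\leq\sqrt\ell$ and that the translates are by distinct elements $a_1,\dots,a_t$. Let $\chi$ be the quadratic character. Weil's theorem \cite[Theorem 5.41]{LN} gives $|\sum_x\chi(\prod_{j\in J}(x-a_j))|\leq (|J|-1)\sqrt\ell$ for each nonempty $J\subseteq[t]$. Hence $\sum_x\prod_{j=1}^t\frac{1-\chi(x-a_j)}{2}\geq 2^{-t}\ell-(t-1)\sqrt\ell$. This sum counts the uncovered elements, apart from a total contribution of at most $t/2$ from $a_1,\dots,a_t$.
\end{proof}

In the next example each vertex assigns distinct random colors to a list of vertex classes, and we take a union bound over sets of (class, color) pairs. Li and Wang \cite{LW} use this device for paths, with a linear order deciding which end of an edge chooses its color. Here the decision is made algebraically, and the classes are so small that disjointness limits the number of trees which can use each of them.

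\begin{example}\label{ex:main}
There exists $m_0$ such that the following holds. Let $\ell\equiv 3\pmod 4$ be a prime power, let $m\geq m_0$ be a multiple of $2\ell^5$ with $\log^2 m\leq 10\ell$, and let $k$ be a positive integer with
\[\kappa:=\frac{\log \ell}{10\log(64k)}\geq 1.\]
If $m\ell\leq n\leq m\ell+km^2$, then there is a $24m$-coloring of $K_n$ with two disjoint vertex sets $Z_0,Z_1$ of size $m\ell/2$, neither of which can be covered by at most $\kappa m$ disjoint monochromatic trees of $K_n$.
\end{example}

\begin{proof}
Since $m$ is large, so is $\ell$. Note that $64k\leq (64k)^\kappa=\ell^{1/10}$ and $\kappa\leq\log \ell$. Set $q=m/\ell$ and $\F=\F_\ell$. Let $Q$ be as in Lemma \ref{lem:squares}, and let $\omega$ be a nondegenerate alternating bilinear form on $\F^4$.

\medskip\noindent
\tbf{Step 1: The vertices.}
Let $\cR=\F^4\times\F\times[m/\ell^5]$, and for $R\in\cR$ write $\xi_R\in\F^4$ and $x_R\in\F$ for its first two entries. Let $Z=\cR\times \F$. We identify $R$ with the set $\{R\}\times\F$ and call it a \tbf{row}. There are $m$ rows, each of size $\ell$. Let $Z_0$ be the union of any $m/2$ rows and let $Z_1=Z\setminus Z_0$.

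For $\xi\in \F^4$ and $z=(R',b)\in Z$, put
\[f_\xi(z)=b+\omega(\xi,\xi_{R'}),\]
and abbreviate $f_{\xi_R}$ to $f_R$. If $y=(R,a)$ and $z=(R',b)$, then $a-f_R(z)=-(b-f_{R'}(y))$. Since $Q\cup(-Q)=\F$, we have
\begin{equation}\label{eq:orient}
a\in f_R(z)+Q\quad\text{or}\quad b\in f_{R'}(y)+Q.
\end{equation}

The other $n-m\ell$ vertices form a set $Y$. Divide $Y$ into $m$ \tbf{blocks}, and divide each block into $k$ \tbf{cells} of size at most $m$. Blocks and cells may be empty, and we regard all of them as distinct objects. A \tbf{hub} is a row, a block, or a cell.

\medskip\noindent
\tbf{Step 2: The coloring.}
Fix sets $P_R\subseteq[16q]$, for $R\in\cR$, such that $|P_R\setminus P_{R'}|\geq 2q$ whenever $R\neq R'$. Uniformly random subsets fail to have this property with probability at most $m^2e^{-q/2}<1$. We use three disjoint palettes: the set $\F\times[16q]$ for the rows, $3m$ colors for the blocks, and $4m$ colors for the cells. Each $z\in Z$ makes the following choices, independently of the other vertices.
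\begin{itemize}
\item Let $R'$ be the row of $z$. For each row $R\neq R'$ in turn, $z$ picks a color $\phi_z(R)$ uniformly from those in $\{f_R(z)+x_R\}\times(P_R\setminus P_{R'})$ which it has not yet picked. Each value of $f_R(z)+x_R$ is taken by exactly $q$ rows $R$, so there are always at least $q$ options.
\item Next, $z$ \tbf{splits} a uniformly random set of $\ceiling{m/k}$ blocks. For each hub $h$ which is an unsplit block or a cell of a split block, in turn, $z$ picks $\phi_z(h)$ uniformly from the colors in the palette for $h$ which it has not yet picked. At most $m$ blocks and at most $2m$ cells are involved, so there are always at least $2m$ options.
\end{itemize}

For $y\in Y$ and $z\in Z$, exactly one hub $h$ containing $y$ has $\phi_z(h)$ defined, and we give $yz$ the color $\phi_z(h)$. By \eqref{eq:orient}, the ends of an edge between different rows can be named $y=(R,a)$ and $z$ so that $a\in f_R(z)+Q$. Fix one such naming and give the edge the color $\phi_z(R)$. Color the inside of each row properly from one further palette of $\ell$ colors, and give one last color to all edges inside $Y$. The number of colors is at most $23m+\ell+1\leq 24m$.

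A \tbf{label} is a pair $(h,i)$, where $h$ is a hub and $i$ is a color in the palette for $h$. If $h$ is a row $R$ and $i=(c,e)$, we also require $e\in P_R$, and we say that the label has \tbf{shift} $c-x_R$. Define
\[\fan(h,i)=\{z\in Z:\phi_z(h)=i\}.\]
Let $\base(h,i)=h$ if $h$ is a block or a cell, and let $\base(R,i)=\{R\}\times(a+Q)$ for a row label with shift $a$.

Fix a color $i$ in one of the first three palettes. Each edge of color $i$ joins the base of some label $(h,i)$ to its fan. The bases of the labels with color $i$ are pairwise disjoint, and so are their fans, because each $\phi_z$ is injective. Moreover, none of these bases meets any of these fans. This is clear for blocks and cells. For $i=(c,e)$, the bases lie in rows $R$ with $e\in P_R$, and the fans lie in rows $R'$ with $e\notin P_{R'}$.

It follows that a monochromatic tree with at least three vertices in $Z$ lies in $\base(h,i)\cup\fan(h,i)$ for some label $(h,i)$, and that it contains a vertex of $h$. Call a set $\Lambda$ of labels \tbf{admissible} if $|\Lambda|\leq\kappa m$ and each hub $h$ occurs in at most $|h|$ of its labels. The labels arising from at most $\kappa m$ \emph{disjoint} trees form an admissible set, and the trees without a label cover at most $2\kappa m$ vertices of $Z$. So it suffices to find an outcome in which, for every admissible $\Lambda$ and $j\in\{0,1\}$, more than $2\kappa m$ vertices of $Z_j$ lie in no base and no fan of $\Lambda$.

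\medskip\noindent
\tbf{Step 3: Vertices which avoid the bases.}
Fix $\Lambda$ and $j$. Nothing in this step depends on the random choices of Step 2. At least $m/4$ rows of $Z_j$ occur in at most $4\kappa$ labels of $\Lambda$ each. As $16^\kappa\leq \ell^{1/15}$, Lemma \ref{lem:squares} shows that every such row has at least $\ell^{14/15}-4\kappa\sqrt\ell\geq \ell^{0.9}$ vertices in no base of $\Lambda$.

Let $s(\xi,a)$ be the number of row labels $(R,i)\in\Lambda$ which have $\xi_R=\xi$ and shift $a$. The rows with $\xi_R=\xi$ contain $m/\ell^3=q/\ell^2$ vertices in total, so admissibility gives $s(\xi,a)\leq q/\ell^2$. Put
\[W(z)=\sum_{\xi\in\F^4}\frac{s(\xi,f_\xi(z))}{q}.\]
If $z$ is uniform in $Z$, then the variables $f_\xi(z)$ are uniform on $\F$, and they are pairwise independent because $\omega$ is nondegenerate. So $W$ has mean at most $\kappa m/(q\ell)=\kappa$. Each summand lies in $[0,\ell^{-2}]$, so $W$ has variance at most $\kappa/\ell^2$. By Chebyshev's inequality, at most $|Z|/\ell^2=m/\ell$ vertices have $W(z)>2\kappa$. Hence there is a set $U\subseteq Z_j$ of at least $m\ell^{0.9}/5$ vertices $z$ which lie in no base of $\Lambda$ and satisfy $W(z)\leq 2\kappa$.

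\medskip\noindent
\tbf{Step 4: Vertices which also avoid the fans.}
Fix $z\in U$. For a row $R$, let $s_R$ be the number of labels $(R,i)\in\Lambda$ with shift $f_R(z)$. Then $s_R\leq\ell\leq q/2$ and $\sum_Rs_R=qW(z)$. Whatever the earlier choices of $z$, the probability that $(R,\phi_z(R))\in\Lambda$ is at most $s_R/q$. Since $1-x\geq 4^{-x}$ for $0\leq x\leq 1/2$, the probability that $z$ avoids the fans of all row labels in $\Lambda$ is at least $4^{-W(z)}\geq 16^{-\kappa}$.

At most $\kappa$ blocks occur in more than $m$ labels of $\Lambda$. The probability that $z$ splits all of these blocks is at least $\big(\frac{m/k-\kappa}{m}\big)^\kappa\geq(2k)^{-\kappa}$. Suppose that it does. Then every block or cell for which $z$ picks a color occurs in at most $m$ labels of $\Lambda$; for cells this follows from admissibility. Each pick has at least $2m$ options, so $z$ avoids the remaining fans with conditional probability at least $4^{-|\Lambda|/(2m)}\geq 2^{-\kappa}$.

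Altogether, $z$ lies in no fan of $\Lambda$ with probability at least $(64k)^{-\kappa}=\ell^{-1/10}$. These events are independent for different $z\in U$. So, except with probability $\exp(-m\ell^{0.8}/40)$, more than $m\ell^{0.8}/10>2\kappa m$ of them occur. There are fewer than $m^3$ labels, so the number of pairs $(\Lambda,j)$ is at most
\[2m^{3\kappa m}\leq 2\exp\big(3m\sqrt{10\ell}\,\log\ell\big).\]
As $\ell$ is large, the union bound gives the required outcome.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:complete}]
If $r$ is bounded or $n>r^3$, then the claimed bound is $O(r)$ and Observation \ref{obs:half} suffices. So let $r$ be large and $r\log^2r\leq n\leq r^3$. Let $\ell$ be the largest number of the form $3^{2j+1}$ which is at most $\min\{n/r,r^{1/6}\}$. Then $\ell\geq(\log^2r)/9$ and $\log\ell\geq\frac1{13}\log(n/r)$. Let $m$ be the largest multiple of $2\ell^5$ which is at most $r/24$, so that $m\geq r/25$, and let $k=\ceiling{n/m^2}\leq 1+625n/r^2$.

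With $\kappa$ as in Example \ref{ex:main}, we have $\kappa m=\Omega\big(r\log(n/r)/\log(2+n/r^2)\big)$. Finally, $\tp_r(K_n)>\kappa m$ follows from Example \ref{ex:main} if $\kappa\geq1$, and from Observation \ref{obs:half} if $\kappa<1$.
\end{proof}

\subsection{Partitioning into trees of distinct colors}

Bal and DeBiasio \cite[Example 3.5]{BD} color a blow-up of $\{0,1\}^r$, with no edges between antipodal classes, so that trees of distinct colors always miss a class. We fill in the missing edges with a bounded number of new colors.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:distinct}]
Apply Example \ref{ex:main} with $k=1$, $m=2\ell^5$, and $n=m\ell$, where $\ell$ is a constant large enough that $m\geq m_0$ and $\kappa\geq 24$. Put $D=24m$. We obtain a $D$-colored complete graph $H$ on $Z_0\cup Z_1$ in which neither $Z_0$ nor $Z_1$ can be covered by $D$ disjoint monochromatic trees. Since $D$ is a constant, we may assume that $s:=r-D\geq1$.

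For each antipodal pair $\{x,\bar x\}$ in $\{0,1\}^s$, take a copy of $H$ and call its two halves $V_x$ and $V_{\bar x}$. All copies use the colors $s+1,\dots,r$. If $x'\notin\{x,\bar x\}$, then $x_i=x_i'$ for some $i\in[s]$, and we use one such color $i$ between $V_x$ and $V_{x'}$. The result is an $r$-colored complete graph on at least $2^{r-D}$ vertices.

Consider any disjoint trees of distinct colors. The $i$th coordinate is constant on the tree of color $i$, for each $i\in[s]$. So some $V_x$ meets none of the trees with colors in $[s]$. There are at most $D$ other trees, each inside a copy of $H$, and they cannot cover $V_x$. Thus $n_0(r)>2^{r-D}$.
\end{proof}

\subsection{A simple upper bound}

\begin{observation}\label{obs:greedy}
Let $G$ be an $r$-colored graph on $N$ vertices with $\alpha(G)\leq\alpha$. For every integer $j\geq0$, there are at most $j$ disjoint monochromatic stars which cover all but at most $Ne^{-j/(\alpha r)}$ vertices.
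\end{observation}

\begin{proof}
One of the stars which prove \eqref{eq:trivial} has at least $N/(\alpha r)$ vertices. Delete it and repeat.
\end{proof}

\section{Lemmas for connecting vertices}\label{sec:lemmas}

\subsection{Random vertex sets}

Assigning vertices to colors at random was used for tree partitions in \cite[Lemma 4.1]{BD}. There the random sets supply neighbors; here they must also supply connections. The connectivity of random vertex sets in highly connected graphs is studied in \cite{CGK}, where a factor of $\log n$ is lost. The next lemma needs no connectivity assumption and has no such loss, because it concerns only an average vertex. It is a vertex analog of the edge sampling lemma of Karger, Klein, and Tarjan \cite{KKT}.

\begin{lemma}\label{lem:sample}
Let $G$ be an $r$-colored graph on $n$ vertices, let $0<t\leq 1/r$, and fix sets $A_i(v)\subseteq N_i(v)$ for all $i$ and $v$. Form disjoint random sets $V_1,\dots,V_r$ by placing each vertex in each $V_i$ with probability $t$, independently of the other vertices. Let
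\begin{itemize}
\item $\cC_i(v)$ be the set of components of $G_i[V_i\setminus\{v\}]$ which meet $A_i(v)$, and
\item $B_i(v)$ be the set of vertices in $A_i(v)\setminus V_i$ which send no edge of color $i$ to a member of $\cC_i(v)$.
\end{itemize}
Then for each $i\in[r]$,
\[\sum_v\E|\cC_i(v)|\leq 2n\qquad\text{and}\qquad \sum_v\E|B_i(v)|\leq 2n\cdot\frac{1-t}{t}.\]
\end{lemma}

\begin{proof}
Let $F$ consist of a spanning tree of each component of $G_i[V_i]$. If $v\in V_i$, then $F$ has an edge from $v$ to every member of $\cC_i(v)$. Also $\cC_i(v)$ is independent of the event $v\in V_i$. Therefore
\[t\sum_v\E|\cC_i(v)|=\E\sum_{v\in V_i}|\cC_i(v)|\leq \E\sum_{v\in V_i}\deg_F(v)\leq 2\,\E|V_i|=2tn.\]

Now fix $v$. For $u\in A_i(v)$, let $E_u$ be the event that $u$ sends no edge of color $i$ to a component of $G_i[V_i\setminus\{u,v\}]$ which meets $A_i(v)$. This is independent of the event $u\in V_i$. We have $u\in B_i(v)$ exactly when $E_u$ holds and $u\notin V_i$, so $\E|B_i(v)|=(1-t)\sum_u\Pr{E_u}$. If instead $E_u$ holds and $u\in V_i$, then $u$ is the only vertex of $A_i(v)$ in some member of $\cC_i(v)$. So $t\sum_u\Pr{E_u}\leq\E|\cC_i(v)|$, and the second inequality follows from the first.
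\end{proof}

When there is a large supply of spare vertices, the following lemma improves on Observation \ref{obs:greedy}.

\begin{lemma}\label{lem:bipartite}
There is an absolute constant $K_0\geq 2$ such that the following holds for all $K\geq K_0$ and $r\geq 2$. Consider an $r$-colored complete $Y,Z$-bipartite graph with $|Y|\geq Kr^2$ and $Z\neq\emptyset$. For some $s\in\{1,r\}$, there are at most $s$ disjoint monochromatic trees which cover all but at most $K^{-s/(4r)}|Z|$ vertices of $Z$, and which use no more vertices of $Y$ than of $Z$.
\end{lemma}

\begin{proof}
The last requirement can be met by deleting the leaves which lie in $Y$, so we ignore it. If some monochromatic component contains at least $|Z|(\log K)/r$ vertices of $Z$, then it misses at most $K^{-1/r}|Z|$ of them, and we take $s=1$. Suppose there is no such component.

Let $\eta=(\log K)/\sqrt K$. Choose $y\in Y$ uniformly at random and set $Z_i=N_i(y)$. For every $i$ with $|Z_i|\geq \eta|Z|/r$, choose $z_i\in Z_i$ uniformly at random. Independently, put each vertex of $Y$ into a uniformly random one of $Y_1,\dots,Y_r$. Whenever $z_i$ is defined, take a tree of color $i$ consisting of $z_i$, the set $N_i(z_i)\cap Y_i$, and all vertices of $Z_i$ which send an edge of color $i$ to that set. These trees are disjoint.

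At most $\eta|Z|$ vertices lie in a set $Z_i$ for which $z_i$ is undefined. Call a triple $(i,z,z')$ with distinct $z,z'\in Z$ \tbf{weak} if $1\leq|N_i(z)\cap N_i(z')|<r\log K$. Then $z$ and $z'$ are in the same component of color $i$, so there are at most $|Z|^2\log K$ weak triples. For each of them,
\[\Pr{z\in Z_i\text{ and }z_i=z'}\leq\frac{r\log K}{|Y|}\cdot\frac{r}{\eta|Z|}\leq\frac{\log K}{\eta K|Z|}.\]
So the expected number of vertices $z$ which lie in some $Z_i$ with $(i,z,z_i)$ weak is at most $|Z|(\log^2K)/(\eta K)=\eta|Z|$. Given $y$ and the $z_i$, every other vertex of $Z$ is missed with probability at most $(1-1/r)^{r\log K}\leq 1/K$. In some outcome, at most $(2\eta+1/K)|Z|\leq K^{-1/4}|Z|$ vertices of $Z$ are missed, and we take $s=r$.
\end{proof}

\subsection{Short paths}

The remaining two lemmas are used only for Theorem \ref{thm:distinct}.

\begin{definition}
Vertices $u,v$ of a graph $H$ are \tbf{$(k,L)$-linked} if, for every set $F\subseteq V(H)\setminus\{u,v\}$ with $|F|\leq k$, the graph $H-F$ has a $u,v$-path of length at most $L$. We allow $u=v$.
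\end{definition}

In the next proof we sample vertices at rate $1/k$ in order to avoid a set of size $k$, as Dinitz and Krauthgamer \cite{DK} do in constructing fault-tolerant spanners.

\begin{lemma}\label{lem:linked}
Let $H$ be a graph on $n$ vertices, let $k\geq 2$ be an integer, and let $M\geq 32k$ and $L\geq 12\log_2n+12$. At most $128k^3n/M$ vertices of $H$ have two neighbors which both have degree at least $M$ and are not $(k,L)$-linked.
\end{lemma}

\begin{proof}
Let $Y$ be the set of such vertices. For $y\in Y$, fix two such neighbors $u_y,u_y'$ and a set $F_y$ which shows that they are not $(k,L)$-linked. Note that $y\in F_y$ and that $u_y,u_y'$ are not adjacent.

Let $W$ contain each vertex independently with probability $1/k$, and let $X$ be the set of vertices of degree at least $M/(4k)$ in $H[W]$. Choose a maximal set $X_0\subseteq X$ whose neighborhoods in $H[W]$ are pairwise disjoint. Then $|X_0|\leq 4k|W|/M$, so $\E|X_0|\leq 4n/M$. By maximality, each $x\in X$ is within distance 2 in $H[W]$ of some $\gamma(x)\in X_0$.

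Call $y\in Y$ \tbf{active} if $F_y\cap W=\emptyset$ and $u_y,u_y'\in X$. With probability at least $1/(4k^2)$, we have $F_y\cap W=\emptyset$ and $u_y,u_y'\in W$. Each of $u_y,u_y'$ has at least $M/2$ neighbors outside $F_y$, so given this event, each lies outside $X$ with probability at most $e^{-M/(16k)}<1/4$. Hence $y$ is active with probability at least $1/(8k^2)$.

We claim that there are never more than $4k|X_0|$ active vertices. Taking expectations then gives $|Y|/(8k^2)\leq 16kn/M$, as required. If the claim fails, then there is a set $I$ of more than $2|X_0|$ active vertices with $y'\notin F_y$ for all distinct $y,y'\in I$. Form a multigraph on $X_0$ with an edge $\gamma(u_y)\gamma(u_y')$ for each $y\in I$. It has a subgraph of minimum degree at least 3, and hence a cycle of length $g\leq 2\log_2n+2$, possibly a loop or a pair of parallel edges. Let $y$ correspond to an edge of this cycle. The other edges of the cycle yield a walk in $H$ from $u_y$ to $u_y'$ of length at most $6g\leq L$, with all of its vertices in $W\cup(I\setminus\{y\})$. This walk avoids $F_y$, a contradiction.
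\end{proof}

Buci\'c, Kor\'andi, and Sudakov \cite{BKS} applied Alon's set-pair inequality \cite{Alon} to covers by trees of distinct colors. We need a version in which lying in different components is replaced by being far apart. We obtain it by the ball growing method of Awerbuch \cite{Awe}.

\begin{lemma}\label{lem:pairs}
Let $J_1,\dots,J_r$ be graphs on the $2N$ distinct vertices $y_1,\dots,y_N,z_1,\dots,z_N$. Suppose that $y_jz_h$ is an edge of some $J_i$ whenever $j\neq h$, and that $y_j$ and $z_j$ are at distance more than $8r\log_2(2N)$ in $J_i$ for all $i$ and $j$. Then $N\leq 2^{r+1}$.
\end{lemma}

\begin{proof}
Decompose each $J_i$ as follows. Choose a vertex of the remaining graph, let $S_\rho$ be the ball of radius $\rho$ around it in that graph, and take the least $\rho\geq0$ with $|S_{\rho+1}|\leq(1+\frac1{4r})|S_\rho|$. Then $(1+\frac1{4r})^\rho\leq 2N$, so $\rho\leq 4r\log_2(2N)$. Remove $S_\rho$ as a \tbf{cluster}, discard $S_{\rho+1}\setminus S_\rho$, and repeat. No edge of $J_i$ joins two clusters, and no cluster contains both $y_j$ and $z_j$.

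At most $r\cdot\frac{2N}{4r}=N/2$ vertices are discarded over all $i$. So there is a set $I$ of at least $N/2$ indices $j$ for which neither $y_j$ nor $z_j$ is ever discarded. Number the clusters of each $J_i$, and for $j\in I$ let $a_j,b_j\in\mathbb{R}^r$ list the clusters of $y_j$ and $z_j$ respectively. For $h\in I$, let $P_h(x)=\prod_{i=1}^r(x_i-b_{h,i})$. For $j,h\in I$ we have $P_h(a_j)\neq0$ if and only if $j=h$. So the $P_h$ are linearly independent multilinear polynomials in $r$ variables, and $|I|\leq 2^r$.
\end{proof}

\section{Monochromatic trees in arbitrary graphs}\label{sec:alpha}

\begin{lemma}\label{lem:nbhd}
Let $r\geq2$. Every nonempty $r$-colored graph has a vertex $v$ and a collection of $s\geq0$ disjoint monochromatic trees such that the set $X$ of uncovered vertices in $N[v]$ satisfies $s+|X|/r\leq 4r$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:sample} with $t=1/r$ and $A_i(v)=N_i(v)$. By averaging, there are a vertex $v$ and an outcome with
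\[\sum_i|\cC_i(v)|+\frac1r\Big(1+\sum_i|B_i(v)|\Big)\leq 2r+\frac{1+2r(r-1)}{r}\leq 4r.\]
For each $i$, take a spanning tree of each member of $\cC_i(v)$. These trees are disjoint because the sets $V_i$ are. They cover $N_i(v)\cap V_i$. So each vertex of $N_i(v)\setminus B_i(v)$ which is in none of the trees sends an edge of color $i$ to a member of $\cC_i(v)$, and we attach it there as a leaf. Now $X\subseteq\{v\}\cup\bigcup_iB_i(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Apply Lemma \ref{lem:nbhd} and delete both the trees and $X$. All of $N[v]$ has been deleted, so the independence number has dropped by at least one. Repeat this until no vertices remain. After at most $\alpha$ rounds we have partitioned $V(G)$ into $s^*$ monochromatic trees and a set $X^*$, where $s^*+|X^*|/r\leq 4\alpha r$.

By Observation \ref{obs:greedy}, at most $\ceiling{\alpha r\log r}$ disjoint monochromatic stars of $G[X^*]$ cover all but at most $|X^*|/r$ of its vertices. Taking the remaining vertices as trivial trees gives a partition into at most $4\alpha r+\ceiling{\alpha r\log r}\leq \alpha r(\log r+5)$ trees.

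(ii) Let $G$ be the disjoint union of $\alpha$ copies of $K_{r^2}$, so that $\tp_r(G)=\alpha\,\tp_r(K_{r^2})$. The case $r=2$ is trivial. For $r\geq3$, the lower bound in Theorem \ref{thm:complete} gives $\tp_r(K_{r^2})=\Omega(r\log r)$.
\end{proof}

If $\alpha\geq2$, then one of the cliques in (ii) can be made arbitrarily large at the cost of halving $c$. So, in contrast to Theorem \ref{thm:HK}, the logarithm does not disappear when $G$ has many vertices.

\section{Monochromatic trees in complete graphs}\label{sec:complete}

\subsection{The order of magnitude}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:complete}]
Since $n/r\geq\log^23>1.2$, the claimed bound is $\Omega(r)$. Let $K=n/(4r^2)$. If $K<K_0$, then $\log(2+n/r^2)=O(1)$, and Observation \ref{obs:greedy} gives $\tp_r(K_n)\leq\ceiling{r\log(n/r)}+r$, which is enough.

Suppose $K\geq K_0$. By Observation \ref{obs:greedy}, at most $2r$ disjoint monochromatic stars leave a set $Z$ of at most $n/4$ vertices uncovered. Let $Y$ be the set of vertices of these stars other than their centers, so $|Y|\geq 3n/4-2r\geq n/2$. Any subset of $Y$ can be removed from the stars without disconnecting them.

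Apply Lemma \ref{lem:bipartite} repeatedly to the unused parts of $Y$ and $Z$ until $Z$ is covered. At most $|Z|$ vertices of $Y$ are used in total, so at least $n/4=Kr^2$ are always available. Let $\sigma$ be the sum of the values of $s$ over all applications but the last. Then $K^{-\sigma/(4r)}n\geq1$, and so
\[\tp_r(K_n)\leq 3r+\frac{4r\log n}{\log K}.\]
This has the required order, since $\log n\leq2\log(n/r)$ and $\log K=\Omega(\log(2+n/r^2))$.
\end{proof}

\subsection{One tree of each color}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:distinct}]
Let $C$ be a sufficiently large integer, and let $G$ be an $r$-colored $K_n$ with $n\geq r^C2^r$. Put $\lambda=\ceiling{\log_2n}$, so that $\lambda$ is large and $r\leq\lambda$. We have
\begin{equation}\label{eq:nlarge}
n>2^{r+1}\lambda^{217}.
\end{equation}
Indeed, if $n\geq4^r$, then $2^{r+1}\leq2\sqrt n$, and if $n<4^r$, then $\lambda\leq 2r$. We make no attempt to optimize the following parameters:
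\[L=\lambda^3,\quad t=\lambda^{-5},\quad (k_1,M_1)=(\lambda^{14},\lambda^{44}),\quad (k_2,M_2)=(\lambda^{53},\lambda^{161}).\]

Say that $z$ is an \tbf{$M$-neighbor} of $y$ if $z\neq y$ and $\deg_i(z)\geq M$, where $i$ is the color of $yz$. Then
\begin{equation}\label{eq:light}
\text{each $z$ is an $M$-neighbor of all but at most $rM$ of the other vertices.}
\end{equation}
Whenever $N_i(y)\neq\emptyset$, fix a vertex $u_i(y)\in N_i(y)$ of largest degree in $G_i$, and call it a \tbf{root} of $y$. The roots of $y$ are distinct.

\medskip\noindent
\tbf{Step 1: Typical vertices.}
Take the random sets of Lemma \ref{lem:sample} with $A_i(y)=\{z\in N_i(y):\deg_i(z)\geq M_1\}$, and let $S=V_1\cup\dots\cup V_r$. We claim that the following holds with probability at least $3/4$.
\begin{itemize}
\item[($*$)] Let $i\in[r]$ and $k\in\{k_1,k_2\}$. If $u,v$ are $(k,2L)$-linked in $G_i$ and $|F|\leq k/(8L)$, then $G_i$ has a $u,v$-path of length at most $2L$ with no internal vertex in $S\cup F$.
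\end{itemize}
This is trivial if $u,v$ are equal or adjacent in $G_i$. Otherwise we can greedily fix, in advance, at least $k/(2L)$ internally disjoint $u,v$-paths of length at most $2L$ in $G_i$. Their interiors miss $S$ independently, each with probability at least $1-2Lrt\geq1/2$. So more than $k/(8L)$ of the interiors miss $S$, except with probability $e^{-k/(32L)}\leq e^{-\lambda^{11}/32}$, and then one of these also misses $F$. A union bound over the at most $2rn^2$ choices of $i,k,u,v$ proves the claim.

Call $y$ \tbf{typical} if
\begin{enumerate}[label=(\alph*)]
\item for all $i\in[r]$ and $j\in\{1,2\}$, any two $M_j$-neighbors of $y$ in $N_i(y)$ are $(k_j,L)$-linked in $G_i$,
\item all but at most $\lambda^{46}$ of the other vertices are $M_1$-neighbors of $y$,
\item $\sum_i(|\cC_i(y)|+|B_i(y)|)\leq\lambda^7$, and
\item no root of $y$ is in $S$.
\end{enumerate}
By Lemma \ref{lem:linked}, at most $256n/\lambda$ vertices fail (a). By \eqref{eq:light}, at most $n/\lambda$ fail (b). By Lemma \ref{lem:sample} and Markov's inequality, the expected number which fail (c) is at most $2rn/(t\lambda^7)\leq 2n/\lambda$. Each vertex fails (d) with probability at most $r^2t\leq1/\lambda$. We may therefore fix an outcome in which ($*$) holds and the set $Y$ of typical vertices has size at least $n/2$.

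\medskip\noindent
\tbf{Step 2: Choosing the roots.}
We show that some $y\in Y$ has the following property.
\begin{itemize}
\item[($**$)] For every $z\neq y$, there is a color $i$ such that $z$ and $u_i(y)$ are $(k_2,2L)$-linked in $G_i$.
\end{itemize}
Suppose not. For each $y\in Y$, choose a vertex $z(y)\neq y$ which violates ($**$). For each root $u_i(y)$, choose a set $F_i(y)$ which shows that $z(y)$ and $u_i(y)$ are not $(k_2,2L)$-linked in $G_i$. Let $F(y)=\bigcup_iF_i(y)$, so $|F(y)|\leq rk_2$. By (a) and the choice of the roots, $z(y)$ is not an $M_2$-neighbor of $y$. So by \eqref{eq:light}, each vertex equals $z(y)$ for at most $rM_2$ vertices $y$.

Define a digraph on $Y$ by putting an arc from $y$ to $y'\neq y$ if $z(y)$ is not an $M_2$-neighbor of $y'$, or if $F(y)$ contains $y'$ or $z(y')$. The out-degrees are at most $(rM_2+1)(rk_2+1)\leq2\lambda^{216}$. By \eqref{eq:nlarge}, there is an independent set $I$ with $|I|\geq n/\lambda^{217}>2^{r+1}$. For $y,y'\in I$, the vertex $z(y)$ is an $M_2$-neighbor of $y'$ if and only if $y\neq y'$. In particular, the $2|I|$ vertices $y$ and $z(y)$ with $y\in I$ are distinct. Let $J_i$ be the graph on these vertices formed by the edges $y'z(y)$ of color $i$ with $y,y'\in I$ distinct.

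Since $8r\log_2(2|I|)\leq L$, Lemma \ref{lem:pairs} shows that for some $i$ and some $y\in I$, there is a path from $z(y)$ to $y$ in $J_i$ of length at most $L$. The vertex before $y$ on this path is $w=z(y')$ for some $y'\neq y$, so $w$ is an $M_2$-neighbor of $y$ in $N_i(y)$. The part of the path from $z(y)$ to $w$ avoids $F_i(y)$, because $I$ is independent and $z(y)\notin F_i(y)$. The root $u_i(y)$ is also an $M_2$-neighbor of $y$ outside $F_i(y)$. So by (a), $G_i-F_i(y)$ has a path from $w$ to $u_i(y)$ of length at most $L$. Together, these two paths contradict the choice of $F_i(y)$.

\medskip\noindent
\tbf{Step 3: Growing the trees.}
Fix $y\in Y$ satisfying ($**$). Begin with the forest consisting of a spanning tree of each member of each $\cC_i(y)$, together with the roots of $y$ as isolated vertices. These pieces are disjoint by (d). We now add paths of length at most $2L$, one at a time. Each is obtained from ($*$), taking $F$ to be the set of vertices of the current forest outside $S$, so its interior is disjoint from the forest.

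By (a), each vertex of $A_i(y)$ is $(k_1,L)$-linked to $u_i(y)$ in $G_i$. First, for every $i$ and every member of $\cC_i(y)$, choose a vertex of $A_i(y)$ in that member and join it to $u_i(y)$ by a path of color $i$. Then go through the vertices of the sets $B_i(y)$, and join each one which is not yet in the forest to $u_i(y)$ by a path of color $i$. By (c), throughout this stage $|F|\leq r+2L\lambda^7\leq3\lambda^{10}\leq k_1/(8L)$, so ($*$) applies.

Next go through the vertices $z\neq y$ which are not $M_1$-neighbors of $y$. If $z$ is not yet in the forest, take the color $i$ given by ($**$) and join $z$ to $u_i(y)$ by a path of color $i$. By (b), throughout this stage $|F|\leq3\lambda^{10}+2L\lambda^{46}\leq k_2/(8L)$, so ($*$) applies again.

The forest now consists of exactly one tree of color $i$ for each root $u_i(y)$. Any uncovered vertex other than $y$ lies in $A_i(y)\setminus(V_i\cup B_i(y))$ for some $i$. It therefore sends an edge of color $i$ to the tree of color $i$, and we attach it as a leaf. If $y$ is still uncovered, attach it to one of its roots. This is a partition into at most $r$ trees of distinct colors.
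\end{proof}

\section{Open Problems}

Theorem \ref{thm:main} leaves the constant factor open, and Example \ref{ex:main} needs more trees than colors only when $r$ is very large.

\begin{problem}
Determine the asymptotic value of $\max_n\tp_r(K_n)$. What is the smallest $r$ such that $\tp_r(K_n)>r$ for some $n$?
\end{problem}

The lower bound in Theorem \ref{thm:distinct} depends on the colors being distinct. Let $n_1(r)$ be the least positive integer such that $\tp_r(K_n)\leq r$ for all $n\geq n_1(r)$. Theorems \ref{thm:complete} and \ref{thm:distinct} give $r^{2+c}\leq n_1(r)\leq r^C2^r$ for large $r$, where $c,C>0$ are absolute constants.

\begin{problem}
Does $n_1(r)$ grow exponentially in $r$?
\end{problem}

Finally, the union bound in Example \ref{ex:main} needs $n/r$ to be larger than $\log r$. Below the range of Theorem \ref{thm:complete}, Observations \ref{obs:half} and \ref{obs:greedy} leave a gap of a factor $O(\log\log r)$.

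\begin{problem}
Determine the order of magnitude of $\tp_r(K_n)$ for $r\leq n\leq r\log^2r$.
\end{problem}

\end{document}
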